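# Delocalization of random band matrices from an effective resistance bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of the theorem of Dubova, Yang, Yau and Yin that the bulk eigenvectors of two-dimensional random band matrices are delocalized. We also recover their local semicircle law. We regard the squared norms of the resolvent blocks as conductances of an electrical network, and show that one energy of this network is almost decreasing along a Brownian flow. The geometry enters only through the largest effective resistance $R$ of the underlying graph. The proof works on any graph of bounded degree, provided the block size is at least $R(\log N)^{14}$.

## 1. Introduction

### 1.1. The result

Let $V$ be a finite set and $S=(S_{ab})_{a,b\in V}$ a symmetric stochastic matrix. Fix $\sigma\in(0,1/2]$, and assume that every diagonal entry and every nonzero entry of $S$ is at least $\sigma$. Attach a block of $n$ indices to each $a\in V$. Put $N=n|V|$, and write $[x]\in V$ for the block of the index $x$.

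Let $H$ be an $N\times N$ Hermitian matrix whose entries on and above the diagonal are independent centered Gaussians, real on the diagonal and circular complex above it, with
$$\mathbb E|H_{xy}|^2=S_{[x][y]}/n .$$
Write $G(z)=(H-z)^{-1}$, and let $m(z)$ be the Stieltjes transform of the semicircle law.

For a matrix $T$ indexed by $V$ and $v\in\mathbb R^V$, put
$$\mathcal E_T(v)=\tfrac12\sum_{a,b}T_{ab}(v_a-v_b)^2 .$$
Let $R\ge1$ be an upper bound for the effective resistances of the network $S$. This means that
$$(v_a-v_b)^2\le R\,\mathcal E_S(v)\qquad\text{for all } v\in\mathbb R^V,\ a,b\in V. \tag{1}$$

**Theorem 1.** Fix $\sigma$ as above, $\kappa\in(0,2)$ and $D,\tau>0$. There are constants $C(\sigma,\kappa)$ and $N_0(\sigma,\kappa,D,\tau)$ with the following property. Suppose that $N\ge N_0$ and
$$n\ge R(\log N)^{14}.$$
Let $z=E+i\eta$ with $|E|\le2-\kappa$ and $(\log N)^{14}/N\le\eta\le1$. Then each of the following holds with probability at least $1-N^{-D}$.

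**(a)** Every unit eigenvector $\psi$ of $H$ with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies
$$\|\psi\|_\infty^2\le 4(\log N)^{14}/N .$$

**(b)** $\displaystyle\max_{x,y}|G_{xy}(z)-m(z)\delta_{xy}|\le C(\log N)^2\Big(\frac Rn+\frac1{N\eta}\Big)^{1/2}.$

**(c)** $\displaystyle\max_a\Big|\frac1n\sum_{[x]=a}G_{xx}(z)-m(z)\Big|\le N^\tau\Big(\frac Rn+\frac1{N\eta}\Big).$

### 1.2. Band matrices

Take $V=(\mathbb Z/L\mathbb Z)^d$ and $n=W^d$. Let $S$ be the walk that stays put or takes one of the $2d$ unit steps, each with probability $\sigma=1/(2d+1)$. For $d=2$ this is exactly the model of [DYYY].

The eigenvalue of $1-S$ at the integer frequency $k\in(-L/2,L/2]^d$ is at least $c_d|k|^2/L^2$. Fourier inversion and Cauchy–Schwarz therefore give
$$(v_a-v_b)^2\le \frac4{L^d}\sum_{k\ne0}\frac{L^2}{c_d|k|^2}\;\mathcal E_S(v).$$
So we may take $R=CL$ for $d=1$, $R=C\log(2L)$ for $d=2$, and $R=C_d$ for $d\ge3$. This proves the following.

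**Corollary 2.** For band matrices and large $N$, the conclusions of Theorem 1 hold if $d\ge2$ and $W\ge(\log N)^8$. They also hold if $d=1$ and $W\ge\sqrt N(\log N)^8$.

In particular, let $d=2$ and $W\ge N^{\mathfrak c}$ for a fixed $\mathfrak c>0$. By part (a), for all $\kappa,\tau,D>0$ and large $N$, the eigenpairs $(\lambda_k,\psi_k)$ of $H$ satisfy
$$\mathbb P\Big(\max_k\|\psi_k\|_\infty^2\,\mathbf 1(|\lambda_k|\le2-\kappa)\le N^{-1+\tau}\Big)\ge1-N^{-D}.$$
This is the main theorem of [DYYY], Theorem 2.2 there.

The control parameter $M_\eta$ of [DYYY] is at most $4\min(W^2,N\eta)$, so $R/n+1/(N\eta)\le C(\log N)/M_\eta$. Parts (b) and (c) therefore give both estimates of their local law, Theorem 2.3.

### 1.3. Previous work and what is new

Yau and Yin [YY] proved delocalization for $d=1$ and $W\ge N^{1/2+\mathfrak c}$. Erdős and Riabov [ER] extended this to general variance profiles and entry distributions. For the Gaussian block model in $d=1$, Ghosal and Remy [GR] proved quantum unique ergodicity in mean square whenever $W^2/N\to\infty$.

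Dubova, Yang, Yau and Yin treated $W\ge N^{\mathfrak c}$ for $d=2$ in [DYYY] and for $d\ge3$ in [DYYY3]. The proof in [DYYY] follows traces of products of arbitrarily many resolvents, called loops, and compares them with deterministic approximations. It also needs propagator bounds, spatial decay, a sum-zero projection and a central-limit-type cancellation.

The simplest earlier proof for $d=2$ that we know is that of Lai and Yang [LY]. They reach $W\ge(\log N)^{1+\epsilon}$ using only loops of length one and two. Their argument bootstraps Schatten norms of resolvent blocks, one-loop estimates, an operator-norm bound on the two-loop error, and a spatial decay profile, with the help of deterministic propagator estimates. Fan, Yang and Yin [FYY] had earlier developed a dynamical argument without higher loops for power-law band matrices.

The new ingredient here is an energy $\Phi$, together with an elementary monotonicity inequality for it (Lemma 4). Delocalization then follows from one Itô computation for $\Phi$ and the usual Schur complement argument. We never approximate a product of resolvents by a deterministic quantity. We use no spatial decay, propagator estimate or fluctuation averaging, and no translation invariance beyond the computation of $R$ above. Part (c) is not needed for delocalization and is proved separately in Section 7.

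To our knowledge, the criterion for general graphs is also new, as is the polylogarithmic band width for $d\ge3$, which [LY] lists as future work. For $d=2$ our powers of $\log N$ are worse than those of [LY]. We do not reprove the separate theorems of [DYYY] on quantum unique ergodicity, quantum diffusion and universality.

### 1.4. The idea

Let $T_{ab}$ be $1/n$ times the squared Hilbert–Schmidt norm of the $(a,b)$ block of $G$. It is enough to bound $\max T_{ab}$.

We build $H$ by a Brownian motion that adds block-diagonal noise last. During that stage, $\dot T=T^2$ up to errors. If $T$ were symmetric and invertible and there were no errors, then $(T^{-1}-(t_1-t))^{-1}$ would be conserved for any fixed $t_1$. We write the quadratic form of this matrix as a Dirichlet variational problem for the network with conductances $T_{ab}$. This has three benefits.

- The antisymmetric part of $T$ contributes with a favorable sign, so it need not be estimated.
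- The Dirichlet form is the squared norm of a commutator with $G$. By the Leibniz rule, its errors are small relative to the form itself.
- The initial value is bounded by the effective resistance.

Several ingredients are borrowed. The characteristic flow comes from [SW, DY, YY], and block-diagonal flows appear in [SYY]. Controlling $G$ through averages of $|G_{xy}|^2$ goes back to [EKYY]. Shortening resolvent products by the Ward identity and norm inequalities is in the spirit of [DYYY3, FYY, LY]. Discarding an antisymmetric part is familiar from energy methods in the tradition of Nash [N]. The condition $n\gg R$ is Thouless's physical criterion [T].

## 2. Notation and the flow

Put $\ell=\log N$, and assume throughout that $N$ is large. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\sigma$ and $\kappa$. An event holds *with high probability* (w.h.p.) if, for every $D$, its probability is at least $1-N^{-D}$ once $N\ge N_0(\sigma,\kappa,D)$.

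We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert–Schmidt and trace norms, and $|v|$ for the Euclidean norm on $\mathbb R^V$. Let $P_a$ be the projection onto block $a$. In products with $N\times N$ matrices, a vector $v\in\mathbb C^V$ stands for $\sum_av_aP_a$.

We use three standard tail bounds, in which $c,C$ are absolute constants.

**(F1)** If $\gamma$ is a standard complex Gaussian vector and $B$ is deterministic, then $\mathbb P(|\gamma^*B\gamma-\operatorname{Tr}B|>u\|B\|_2)\le Ce^{-cu}$ for $u>0$. This is the Hanson–Wright inequality [RV].

**(F2)** An $n\times n$ GUE or complex Ginibre matrix with entry variance at most $1/n$ has norm at most $C$ with probability at least $1-Ce^{-n}$ [V, §4.4].

**(F3)** A continuous local martingale $M$ started at $0$ satisfies $\mathbb P(\exists t:M_t\ge u,\ \langle M\rangle_t\le v)\le e^{-u^2/(2v)}$ for $u,v>0$ [RY, §IV.3].

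Fix $z$ as in Theorem 1 and write $m=m(z)$. Recall that
$$z+m=-1/m,\qquad |m|\le1,\qquad \operatorname{Im}m\gtrsim1 .$$
Put $t_0=1-\sigma$ and
$$S_t=\frac t{t_0}(S-\sigma\,\mathrm{Id})\quad(0\le t\le t_0),\qquad S_t=S-(1-t)\,\mathrm{Id}\quad(t_0\le t\le1).$$
The entries of $S_t$ are nondecreasing in $t$, and its row sums equal $t$. Let $H_t$ be the Hermitian process whose entries on and above the diagonal are independent time-changed Brownian motions with variances $(S_t)_{[x][y]}/n$. Then $H_0=0$, and we may take $H_1=H$. Define
$$z_t=z+(1-t)m,\qquad \eta_t=\operatorname{Im}z_t\in[\eta,2],\qquad G_t=(H_t-z_t)^{-1}.$$
Thus $G_0=m\,\mathrm{Id}$ and $G_1=G(z)$. We usually omit the time index from $H_t$, $G_t$ and the quantities
$$g_a=\frac1n\operatorname{Tr}(P_aG)-m,\qquad T_{ab}=\frac1n\|P_aGP_b\|_2^2 .$$

The Ward identity $GG^*=G^*G=\eta_t^{-1}\operatorname{Im}G$ shows that $T$ has equal row and column sums:
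$$\sum_bT_{ab}=\sum_bT_{ba}=w_a:=\frac{\operatorname{Im}(m+g_a)}{\eta_t}\in(0,\eta_t^{-2}]. \tag{2}$$
Directly from the definitions,
$$\|[G,v]\|_2^2=2n\,\mathcal E_T(v)\qquad(v\in\mathbb R^V). \tag{3}$$

For $t\ge t_0$ the increment $dH$ is block diagonal, with covariation
$$\operatorname{Tr}(dH\,Z)\,\overline{\operatorname{Tr}(dH\,Z')}=\frac1n\sum_{[x]=[y]}Z_{xy}\overline{Z'_{xy}}\,dt. \tag{4}$$
In particular $dH\,G\,dH=(m+g)\,dt$. Since $dz_t=-m\,dt$, Itô's formula gives
$$dG=G(g\,dt-dH)G .$$
By (4), $dG_{xy}\,d\overline{G_{xy}}=n^{-1}\sum_{[u]=[v]}|G_{xu}|^2|G_{vy}|^2\,dt$. Summing over $x$ and $y$ in two blocks, we obtain for $t\ge t_0$
$$dT_{ab}=(T^2)_{ab}\,dt+\frac2n\operatorname{Re}\operatorname{Tr}\big[(g\,dt-dH)\,GP_bG^*P_aG\big]. \tag{5}$$

In Sections 3 and 5, $K\ge1$ is any deterministic number such that
$$\varepsilon:=(K/n)^{1/2}\le\ell^{-6}.$$
We choose $K$ in Section 6.

## 3. A bound on $T$ gives the local law

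This step is standard. Put $\theta_t=\max_{x,y}|(G_t)_{xy}-m\delta_{xy}|$, so that $\|g\|_\infty\le\theta_t$.

**Lemma 3.** W.h.p. the following holds for all $t\in[0,1]$. If $\max_{a,b}T_{ab}\le K$ throughout $[0,t]$, then $\theta_t\lesssim\ell^2\varepsilon$.

*Proof.* We first record a stability bound. Write $S_t=\alpha\,\mathrm{Id}+S'$ with $\alpha=(t-t_0)_+\le\sigma$. Then $S'$ has nonnegative entries and row sums at most $1-\sigma$. Since $\operatorname{Re}m^2\le1-(\operatorname{Im}m)^2$, we have $|1-\alpha m^2|-(1-\sigma)\ge\sigma(\operatorname{Im}m)^2$. Therefore
$$\|v\|_\infty\lesssim\|(1-m^2S_t)v\|_\infty\qquad(v\in\mathbb C^V). \tag{6}$$

We claim that there is a constant $C_1\ge1$ such that, for each fixed $t$, w.h.p.
$$\max T_{ab}\le K\ \text{ and }\ \theta\le\ell^{-3}\quad\Longrightarrow\quad\theta\le C_1\ell^2\varepsilon. \tag{7}$$

Let $I=\{x,y\}$, where $x=y$ is allowed. Let $G^I$ be the resolvent at $z_t$ of $H$ with the rows and columns in $I$ removed, extended by zeros. The Schur complement formulas are
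$$(G_{II})^{-1}=H_{II}-z_t-(HG^IH)_{II},\qquad G^I_{uv}=G_{uv}-G_{uI}(G_{II})^{-1}G_{Iv}.$$
Under the hypotheses of (7), the second formula gives $G^I_{uv}=G_{uv}+O(\theta^2)$ for $u,v\notin I$. Put $s_{uv}=(S_t)_{[u][v]}/n$. For $i,j\in I$ it follows that
$$\sum_us_{iu}G^I_{uu}=tm+(S_tg)_{[i]}+O(\theta^2+n^{-1}),$$
$$\sum_{u,v}s_{iu}|G^I_{uv}|^2s_{vj}\lesssim\frac{(S_tTS_t)_{[i][j]}}n+\theta^4\le\varepsilon^2+\theta^4 .$$

Conditionally on $G^I$, the entry $(HG^IH)_{ij}$ is a Gaussian quadratic form. Its mean is $\delta_{ij}$ times the first sum. By (F1), w.h.p. it differs from its mean by at most $\ell^2$ times the square root of the second sum. Also $|H_{ij}|\le\ell n^{-1/2}\le\ell\varepsilon$ w.h.p. Using $-z_t-tm=1/m$, we get, simultaneously for all $I$,
$$(G_{II})^{-1}=\operatorname{diag}\big(m^{-1}-(S_tg)_{[i]}\big)_{i\in I}+O\big(\ell^2(\varepsilon+\theta^2)\big).$$
Inverting this matrix of size at most two gives
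$$G_{xy}-m\delta_{xy}=\delta_{xy}\,m^2(S_tg)_{[x]}+O\big(\ell^2(\varepsilon+\theta^2)\big).$$
Average over $x=y$ in a block and apply (6). This yields $\|g\|_\infty\lesssim\ell^2(\varepsilon+\theta^2)$, and hence $\theta\lesssim\ell^2(\varepsilon+\theta^2)$. Since $\ell^2\theta\le1/\ell$, (7) follows.

By a union bound, (7) holds w.h.p. at every point of the grid $N^{-20}\mathbb Z\cap[0,1]$. By (F3), w.h.p. no entry of $H_t$ moves by more than $\ell N^{-10}$ within a grid interval. Since $\|G_t\|\le N$, the resolvent identity shows that $\theta$ then moves by at most $N^{-6}$.

Now induct along the grid, starting from $\theta_0=0$. If $\theta\le C_1\ell^2\varepsilon$ at one grid point, then $\theta\le2C_1\ell^2\varepsilon\le\ell^{-3}$ up to the next one. There (7) applies again, as long as $\max T_{ab}\le K$. ∎

## 4. The energy

Put
$$\omega=\frac{\operatorname{Im}m}{\eta_t},\qquad \mu=\frac{\operatorname{Im}m}{\eta_t-\eta/2}-\omega>0 .$$
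Both $\omega$ and $\omega+\mu$ solve $\dot u=u^2$. Together with (2), this gives
$$\dot\mu=\mu^2+2\omega\mu,\qquad |w_a-\omega|\le\|g\|_\infty/\eta_t. \tag{8}$$

Define four matrices indexed by $V$:
$$A=\tfrac12(T+T^{\mathsf T}),\qquad J=\operatorname{diag}(w_a+\mu),\qquad \Gamma=(J-A)^{-1},\qquad Y=A+A\Gamma A.$$
By (2), $\langle v,(J-A)v\rangle=\mathcal E_T(v)+\mu|v|^2$. So $\Gamma$ exists and is positive definite. It is the Green function of the network $A$ with killing rate $\mu$. The convergent expansion $\Gamma=\sum_{j\ge0}(J^{-1}A)^jJ^{-1}$ shows that $\Gamma$ and $Y$ have nonnegative entries, and that
$$\Gamma A=J^{-1}Y,\qquad \Gamma=J^{-1}+J^{-1}YJ^{-1}. \tag{9}$$

Let $h$ be the indicator function of a set of one or two vertices. Define
$$\Phi=\Phi(h)=\langle h,Yh\rangle,\qquad \Phi^*=\max_h\Phi(h).$$
Taking $h=\mathbf 1_{\{a,b\}}$ and using $\langle h,Th\rangle=\langle h,Ah\rangle\le\Phi$, we see that
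$$T_{ab}\le\Phi^*,\qquad Y_{ab}\le\Phi^*. \tag{10}$$

Completing the square gives the variational formula $\Phi=\max_{\phi\in\mathbb R^V}\Psi(\phi)$, where
$$\Psi(\phi)=\langle h,Ah\rangle+2\langle\phi,Ah\rangle-\mathcal E_T(\phi)-\mu|\phi|^2=\sum_{a,b}k_{ab}T_{ab}-\mu|\phi|^2 .$$
Here, with $f=h+\phi$,
$$k_{ab}=h_af_b+\phi_ah_b-\tfrac12(\phi_a-\phi_b)^2=f_af_b-\tfrac12(\phi_a^2+\phi_b^2). \tag{11}$$
From now on $\phi$ denotes the maximizer, and $f$ and $k$ are the corresponding quantities. They satisfy
$$\phi=\Gamma Ah\ge0,\qquad Af=J\phi,\qquad \mathcal E_T(\phi)+\mu|\phi|^2=\langle\phi,Ah\rangle\le\Phi. \tag{12}$$

The next lemma is the heart of the proof. It says that the main term $T^2$ of (5), combined with the growth of $\mu$, can increase $\Phi$ only through the small error $g$.

**Lemma 4.** Deterministically,
$$\sum_{a,b}k_{ab}(T^2)_{ab}-\dot\mu|\phi|^2\le\frac{4\|g\|_\infty}{\eta_t}\,\Phi .$$

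*Proof.* Write $\phi^2$ for the vector $(\phi_a^2)$. The row sums of $T^2$ are $Tw$, and its column sums are $T^{\mathsf T}w$. The second form of (11) and the inequality $\langle u,v\rangle\le|(u+v)/2|^2$ give
$$\sum_{a,b}k_{ab}(T^2)_{ab}=\langle T^{\mathsf T}f,Tf\rangle-\langle w,A\phi^2\rangle\le|Af|^2-\langle w,A\phi^2\rangle .$$
Since $Af=J\phi$, the right side equals $\mu^2|\phi|^2+\langle w,\rho\rangle$, where
$$\rho_a:=(w_a+2\mu)\phi_a^2-(A\phi^2)_a=2\phi_a(Ah)_a-\sum_bA_{ab}(\phi_a-\phi_b)^2 .$$
To check the last equality, expand the square and use $Af=J\phi$ again.

The first expression for $\rho$ gives $\sum_a\rho_a=2\mu|\phi|^2$. By (8), the left side of the lemma is therefore at most
$$\sum_a(w_a-\omega)\rho_a\le\frac{\|g\|_\infty}{\eta_t}\sum_a|\rho_a| .$$
The second expression for $\rho$ and (12) give $\sum_a|\rho_a|\le2\langle\phi,Ah\rangle+2\mathcal E_T(\phi)\le4\Phi$. ∎

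The resistance bound (1) is used only in the next lemma.

**Lemma 5.** At time $t_0$, w.h.p. $\Phi^*\lesssim K_0:=R+1/(|V|\eta)$.

*Proof.* Each block row of $H=H_{t_0}$ has at most $1/\sigma$ nonzero blocks. By (F2), w.h.p.
$$\|H\|\le\max_a\sum_b\|P_aHP_b\|\lesssim1 .$$
By (F1), w.h.p. $\|P_aHP_b\|_2^2\ge nS_{ab}/2$ for all $a\ne b$. On these events, the identity $[H,v]=-(H-z_{t_0})[G,v](H-z_{t_0})$ and (3) give, for every real $v$,
$$n\,\mathcal E_S(v)\le\|[H,v]\|_2^2\lesssim\|[G,v]\|_2^2=2n\,\mathcal E_T(v).$$

At time $t_0$ we have $\eta_{t_0}\asymp1$ and $\mu\gtrsim\eta$. Comparing $v_a$ with the entry of $v$ of smallest modulus and using (1), we obtain
$$v_a^2\le2R\,\mathcal E_S(v)+\frac{2|v|^2}{|V|}\lesssim K_0\,\langle v,\Gamma^{-1}v\rangle .$$
Taking $v$ to be column $b$ of $\Gamma$ gives $\Gamma_{ab}^2\lesssim K_0\Gamma_{bb}$. Hence $\max\Gamma_{ab}\lesssim K_0$. By (2), the row sums of $A$ are $O(1)$, so $\Phi^*\le4\max Y_{ab}\lesssim K_0$. ∎

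## 5. Evolution of the energy

**Proposition 6.** Fix $h$. On $[t_0,1]$ we have $d\Phi=\beta\,dt+dM$, where $M$ is a continuous local martingale with $M_{t_0}=0$. At every time at which $\Phi^*\le K$ and $\|g\|_\infty\lesssim\ell^2\varepsilon$,
$$\beta\le C\,\frac{\ell^2\varepsilon^{1/2}K}{\eta_t},\qquad \frac{d\langle M\rangle}{dt}\le C\,\frac{\varepsilon K^2}{\eta_t}.$$

*Proof.* **Step 1: Itô's formula.** Since $w=A\mathbf 1$, the energy $\Phi$ is a rational function of $(A,\mu)$. It is smooth wherever $J-A$ is positive definite. Let primes refer to nearby data $(A',\mu')$. Completing the square around the old maximizer $\phi$ gives
$$\Phi'=\Psi'(\phi)+\langle\xi,\Gamma'\xi\rangle,\qquad \xi=A'f-J'\phi .$$
By (12),
$$\xi_a=\sum_b(A'-A)_{ab}(f_b-\phi_a)-(\mu'-\mu)\phi_a .$$
Both $\Psi'(\phi)-\Psi(\phi)$ and $\xi$ are linear in the increment of the data. So these formulas identify the first two derivatives of $\Phi$, and Itô's formula reads
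$$d\Phi=\sum_{a,b}k_{ab}\,dT_{ab}-\dot\mu|\phi|^2dt+\sum_{a,b}\Gamma_{ab}\,d\xi_a\,d\xi_b,\qquad d\xi_a:=\sum_b(f_b-\phi_a)\,dA_{ab}. \tag{13}$$

Insert (5). By Lemma 4, the terms containing $T^2$ and $\dot\mu$ contribute at most $C\ell^2\varepsilon K/\eta_t$ to $\beta$. It remains to bound the trace term coming from (5) and the last sum in (13).

**Step 2: norm bounds.** Since $\|g\|_\infty=o(1)$, (2) gives $w_a\asymp1/\eta_t$. We have
$$\|G\|\le\frac1{\eta_t},\qquad \|P_aGP_b\|_2^2\le nK,\qquad \|GP_a\|_2^2\lesssim\frac n{\eta_t},\qquad \|GP_a\|^2\le\frac{n\varepsilon}{\eta_t}. \tag{14}$$
The second bound is (10), and the third is (2). The fourth follows from the Ward identity:
$$\eta_t\|GP_a\|^2=\|P_a(\operatorname{Im}G)P_a\|\le\|P_aGP_a\|_2\le\sqrt{nK}=n\varepsilon .$$
The same bounds hold with $G^*$ in place of $G$. Up to constants, they also hold with the projection $h$ in place of $P_a$ or $P_b$.

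Put $X=[G,\phi]$, so that $X^*=[\phi,G^*]$. By (3), (9), (10) and (12),
$$\|X\|_2^2\le2nK,\qquad \|\phi\|_\infty\lesssim\eta_tK,\qquad 0\le\Gamma_{ab}\lesssim\eta_t\delta_{ab}+\eta_t^2K. \tag{15}$$

**Step 3: the trace term.** By the first form of (11),
$$\sum_{a,b}k_{ab}\,GP_bG^*P_aG=G\big(fG^*h+hG^*\phi-\tfrac12[\phi,X^*]\big)G .$$
Any block-diagonal matrix $B$ commutes with $\phi$, so $[GBG,\phi]=XBG+GBX$. Hence
$$\operatorname{Tr}\big(BG[\phi,X^*]G\big)=\operatorname{Tr}\big([GBG,\phi]X^*\big)=\operatorname{Tr}\big(B(GX^*X+XX^*G)\big).$$
Apply this with $B=g\,dt-dH$. The trace term becomes $\frac2n\operatorname{Re}\operatorname{Tr}[(g\,dt-dH)Z]$, where
$$Z=(GfG^*h)(hG)+(Gh)(hG^*\phi G)-\tfrac12(XX^*)G-\tfrac12G(X^*X).$$

By (14), (15) and $K=n\varepsilon^2$,
$$\|GfG^*h\|_2\le\|Gh\|\,\|hG^*h\|_2+\|G\|\,\|\phi\|_\infty\|G^*h\|_2\lesssim K\Big(\frac n{\varepsilon\eta_t}\Big)^{1/2}.$$
The same bound holds for $\|hG^*\phi G\|_2$. Therefore
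$$\|Z\|_1\lesssim K\Big(\frac n{\varepsilon\eta_t}\Big)^{1/2}\Big(\frac n{\eta_t}\Big)^{1/2}+\frac{nK}{\eta_t}\lesssim\frac{nK}{\varepsilon^{1/2}\eta_t}.$$
The contribution to $\beta$ is thus at most $\frac2n\|g\|_\infty\|Z\|_1\lesssim\ell^2\varepsilon^{1/2}K/\eta_t$.

The martingale part is $dM=-\frac2n\operatorname{Re}\operatorname{Tr}(dH\,Z)$. For any two matrices,
$$\sum_c\|P_cZ_1Z_2P_c\|_2^2\le\|Z_1\|_2^2\,\max_c\|Z_2P_c\|^2 .$$
Apply this to the first and third terms of $Z$, and to the adjoints of the other two. We have $\|hGP_c\|^2\lesssim nK$ and $\|XX^*\|_2\le2nK$, so (4) and (14) give
$$\frac{d\langle M\rangle}{dt}\le\frac4{n^3}\sum_c\|P_cZP_c\|_2^2\lesssim\frac1{n^3}\Big(\frac{nK^2}{\varepsilon\eta_t}\cdot nK+(nK)^2\cdot\frac{n\varepsilon}{\eta_t}\Big)=\frac{2\varepsilon K^2}{\eta_t}.$$

**Step 4: the second-order term.** By (5) and $\phi_aP_a=\phi P_a$, the martingale part of $d\xi_a$ is
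$$-\frac1n\operatorname{Re}\operatorname{Tr}\big[dH\,(UP_aG+\widetilde UP_aG^*)\big],$$
where
$$U=G(fG^*-G^*\phi)=GhG^*+GX^*,\qquad \widetilde U=G^*(fG-G\phi)=G^*hG-G^*X .$$
The Ward identity gives $\|GhG^*\|_2=\|G^*hG\|_2=\eta_t^{-1}\|h(\operatorname{Im}G)h\|_2$. So by (14) and (15),
$$\|U\|_2^2+\|\widetilde U\|_2^2\lesssim nK/\eta_t^2 .$$

Since $\Gamma$ is real and positive definite, any complex vectors $\zeta,\tilde\zeta$ satisfy
$$\big\langle\operatorname{Re}(\zeta+\tilde\zeta),\Gamma\operatorname{Re}(\zeta+\tilde\zeta)\big\rangle\le2\zeta^*\Gamma\zeta+2\tilde\zeta^*\Gamma\tilde\zeta .$$
By (4), it therefore suffices to bound
$$\Sigma=\frac1{n^3}\sum_{[x]=[y]}\ \sum_{a,b}\Gamma_{ab}\,|(UP_aG)_{xy}|\,|(UP_bG)_{xy}| .$$
The term with $\widetilde U$ and $G^*$ is bounded in the same way. By (14) and Cauchy–Schwarz,
$$\sum_{[x]=[y]}\sum_a|(UP_aG)_{xy}|^2=\sum_{a,c}\|P_cUP_aGP_c\|_2^2\le nK\,\|U\|_2^2,$$
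$$\sum_{[x]=[y]}\Big(\sum_a|(UP_aG)_{xy}|\Big)^2\le\sum_c\|P_cU\|_2^2\,\|GP_c\|_2^2\lesssim\frac n{\eta_t}\,\|U\|_2^2 .$$
The bound on $\Gamma$ in (15) now gives
$$\Sigma\lesssim\frac1{n^3}\Big(\eta_t\cdot nK+\eta_t^2K\cdot\frac n{\eta_t}\Big)\frac{nK}{\eta_t^2}=\frac{2\varepsilon^2K}{\eta_t}.$$
Adding the contributions of Steps 1, 3 and 4 proves the bound on $\beta$. ∎

## 6. Proof of Theorem 1(a) and (b)

Take $K=C_0K_0$, with $C_0=C_0(\sigma,\kappa)\ge1$ so large that:

- $\Phi^*\le K/2$ at time $t_0$ w.h.p., which is possible by Lemma 5;
- $\max T_{ab}\le K$ on $[0,t_0]$, which is possible by (2), since $\eta_t\gtrsim1$ there.

The hypotheses of the theorem give
$$\varepsilon^2=C_0\Big(\frac Rn+\frac1{N\eta}\Big)\le2C_0\,\ell^{-14}.$$
In particular $\varepsilon\le\ell^{-6}$, as required in Sections 3 and 5.

Let $t_*$ be the first time in $[t_0,1]$ at which $\Phi^*\ge K$, with $t_*=1$ if there is none. Consider the intersection of the events in Lemmas 3 and 5. On this event, (10) gives $\max T_{ab}\le K$ on $[0,t_*]$. Lemma 3 then gives $\|g\|_\infty\lesssim\ell^2\varepsilon$ on that interval. So Proposition 6 applies on $[t_0,t_*]$.

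Since $\int_{t_0}^1dt/\eta_t\lesssim\ell$ and $\varepsilon\lesssim\ell^{-7}$, we obtain for every $h$
$$\Phi_{t_*}(h)\le\frac K2+CK\ell^{-1/2}+M_{t_*},\qquad \langle M\rangle_{t_*}\le CK^2\ell^{-6}.$$
By (F3), the probability that the second bound holds and $M_{t_*}\ge K/4$ is at most $e^{-c\ell^6}$. There are at most $N^2$ choices of $h$. So w.h.p. $\Phi^*<K$ at time $t_*$, and by continuity this forces $t_*=1$. We have proved that w.h.p.
$$\max_{a,b}T_{ab}\le K\quad\text{throughout }[0,1]. \tag{16}$$
Lemma 3 at $t=1$ now gives part (b).

For part (a), take $\eta=\ell^{14}/N$. Apply (b) on an $\eta$-net of energies in $[-2+\kappa,2-\kappa]$ with at most $N$ points. W.h.p., $|G_{xx}(E+i\eta)|\le2$ for every $x$ and every $E$ in the net. Let $\psi$ be a unit eigenvector with eigenvalue $\lambda\in[-2+\kappa,2-\kappa]$, and choose $E$ in the net with $|\lambda-E|\le\eta$. The spectral theorem gives
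$$|\psi(x)|^2\le2\eta\operatorname{Im}G_{xx}(E+i\eta)\le4\eta .$$
This proves (a), and with it the delocalization theorem of [DYYY]. ∎

## 7. The averaged law: proof of Theorem 1(c)

This is a fluctuation averaging estimate of the kind studied in [EKY]. Given (16), it has a direct Gaussian proof.

We work at $t=1$. Put $s_{xy}=S_{[x][y]}/n$ and $\partial_{xy}=\partial/\partial H_{xy}$, a Wirtinger derivative if $x\ne y$. For polynomials $F$ in the entries of $H$, $G$ and $G^*$ we have
$$\mathbb E[H_{xy}F]=s_{xy}\,\mathbb E[\partial_{yx}F].$$
Also $\partial_{yx}G_{uv}=-G_{uy}G_{xv}$, and the same rule holds for $G^*$. Define
$$Q_a=\frac1n\sum_{[x]=a}\sum_y(H_{xy}-s_{xy}\partial_{yx})G_{yx}=1+(m+g_a)\big(z+m+(Sg)_a\big).$$
The second equality uses $HG=\mathrm{Id}+zG$. It also shows that $\overline{Q_a}$ is given by the first expression with $G^*$ in place of $G$. Since $z+m=-1/m$,
$$\big((1-m^2S)g\big)_a=-mQ_a+m\,g_a(Sg)_a .$$
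By part (b), $\|g\|_\infty=o(1)$ w.h.p. So (6) gives $\|g\|_\infty\lesssim\max_a|Q_a|$ w.h.p. By Markov's inequality and a union bound, it suffices to prove
$$\mathbb E|Q_a|^{2p}\le C_p(K/n)^{2p}\qquad\text{for each fixed integer }p\ge1. \tag{17}$$

Expand $|Q_a|^{2p}$ using indices $x_i,y_i$ with $[x_i]=a$, for $1\le i\le2p$. Put $H^{(i)}=H_{x_iy_i}$. Let $F_i=G_{y_ix_i}$ for $i\le p$ and $F_i=(G^*)_{y_ix_i}$ for $i>p$. Let $\nabla_i^j$ denote $s_{x_iy_i}\partial_{y_ix_i}$ acting on the factor $F_j$ only.

Integrate every $H^{(i)}$ by parts. It either pairs with another $H^{(j)}$ or becomes $\sum_j\nabla_i^j$. In the second case, the term $j=i$ cancels the derivative subtracted in the definition of $Q_a$. Thus
$$\mathbb E\prod_i\big[(H^{(i)}-\nabla_i^i)F_i\big]=\sum_\pi\ \prod_{\{i,j\}\in\pi}\mathbb E\big[H^{(i)}H^{(j)}\big]\cdot\mathbb E\Big[\prod_{i\text{ unpaired}}\Big(\sum_{j\ne i}\nabla_i^j\Big)\,F_1\cdots F_{2p}\Big],$$
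where $\pi$ runs over the partial pairings of $\{1,\dots,2p\}$. A pair $\{i,j\}$ forces $(x_j,y_j)=(y_i,x_i)$ and contributes the weight $s_{x_iy_i}$.

Carry out the derivatives. The number of resulting terms depends only on $p$. A term with $q$ pairs has $2p-q$ weights $s$, and it has $4p-2q$ summation variables and the same number of resolvent entries.

Each variable occurs once as a row index and once as a column index. No entry carries the same variable twice, because no derivative acts on its own factor. So the entries form cycles of length at least two.

Put $T_{\max}=\max_{b,c}T_{bc}$, and fix the blocks of all variables. For a cycle of length $r\ge2$, the sum of absolute values is the trace of a product of $r$ matrices, each of Hilbert–Schmidt norm at most $(nT_{\max})^{1/2}$. This sum is therefore at most $(nT_{\max})^{r/2}$.

Now sum over the blocks, using $\sum_bS_{ab}=1$. Including the prefactor $n^{-2p}$, the term is at most
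$$n^{-2p}\,n^{-(2p-q)}\,\mathbb E(nT_{\max})^{2p-q}\le n^{-2p}\,\mathbb E(1+T_{\max})^{2p}.$$
By (16), $T_{\max}\le K$ w.h.p. By (2), $T_{\max}\le N^2$ always. This proves (17) and completes the proof of Theorem 1. ∎
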